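\documentclass[a4paper,leqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Vv}{\mathcal{V}}

\begin{document}

\title{Large prime factors\\ of the numerators of Bernoulli numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_k$ be the numerator of $|B_k|/k$, where $B_k$ is the Bernoulli number of even index $k$. We call $k$ an irregular index if $N_k$ has a prime factor $p>k+1$, that is, if $k$ belongs to an irregular pair $(p,k)$. We prove that almost every even integer is an irregular index. More precisely, for any function $\varepsilon$ tending to zero, $N_k$ has a prime factor larger than $\varepsilon(k)\,k\log\log k$ for almost all even $k$. We also bound, uniformly in a finite set $S$ of primes, the number of numerators composed of primes in $S$. Finally, we show that there are arbitrarily large $x$ for which the number of irregular primes up to $x$ is $\gg \log x/\log\log x$. The proofs are unconditional. They compare two estimates for the number of distinct products of even zeta values with bounded exponents.
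\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The primes dividing Bernoulli numbers have been studied since Kummer related them to class numbers of cyclotomic fields. They have been tabulated extensively, but few general facts about them have been proved (see for example \cite{Car54}, \cite{Sie64}, \cite{BL12}, and \cite{LPP15}).

In this paper, we study how large these primes must be. For an even integer $k\geq 2$, write
$$
|\zeta(1-k)|=\frac{|B_k|}{k}=\frac{N_k}{D_k}
$$
in lowest terms. Recall that $(p,k)$ is an \emph{irregular pair} if $p$ is a prime with $p\geq k+3$ that divides $N_k$. In this case $p$ is an \emph{irregular prime}, and we will call $k$ an \emph{irregular index}. For $p\geq k+3$, the theorems of Herbrand and Ribet (see \cite[\S6.3]{Was97} and \cite{Rib76}) say that $(p,k)$ is irregular exactly when the $\omega^{1-k}$-eigenspace of the $p$-class group of $\Q(\mu_p)$ is nontrivial, where $\omega$ is the Teichm\"uller character.

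One has $N_k=1$ for $k=2,4,6,8,10,14$, and it is natural to ask whether all other even integers are irregular indices. Although $\log N_k\sim k\log k$, size alone does not answer this question. A prime $p<k$ divides $N_k$ to a high power when $k$ is close to a zero of a $p$-adic $L$-function, and we have no useful control of these zeros that is uniform in $p$.

The closest earlier result is due to B\'erczes and Luca \cite{BL12}. Using lower bounds for linear forms in logarithms, they found a prime factor $\gg\log k$ of the numerator of $B_k$ for almost all even $k$. That numerator is also divisible by the primes $p\mid k$ with $p-1\nmid k$, but these are smaller than $k$ and have no bearing on irregularity. There are infinitely many irregular indices, since there are infinitely many irregular primes (see \cite{Jen15}, \cite{Car54}). As far as we know, it had not been shown that they have positive upper density.

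We prove three theorems. The first one, obtained in \S\ref{section: almost all}, answers the above question outside a set of density zero. Let $P(n)$ be the largest prime factor of $n$, with $P(1):=1$.

\begin{theorem}\label{theorem: main}
For $K\geq 16$ and $y\geq K+1$, we have
$$
|\{k\leq K\text{ even}\,:\,P(N_k)\leq y\}|\ll \frac{y}{\log\log K}\,.
$$
Consequently, if $\varepsilon(k)\rightarrow 0$ as $k\rightarrow\infty$, then $P(N_k)>\varepsilon(k)\,k\log\log k$ for almost all even $k$.
\end{theorem}

The choice $y=K+1$, together with Ribet's theorem, gives the following.

\begin{corollary}\label{corollary: index}
All but $O(K/\log\log K)$ even integers $k\leq K$ are irregular indices. In particular, for almost every even $k$ there is a prime $p\geq k+3$ such that the $\omega^{1-k}$-eigenspace of the $p$-class group of $\Q(\mu_p)$ is nontrivial.
\end{corollary}

We do not settle the question for every $k$, since our arguments treat many indices at once. The exceptional set does become much thinner if one asks for a smaller prime factor. This follows from our second theorem, proved in \S\ref{section: prescribed}, in which the bound does not depend on the size of the primes involved.

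\begin{theorem}\label{theorem: S}
Let $S$ be a set of $s$ primes and let $K\geq 16$. The number of even $k\in(K/2,K]$ such that all prime factors of $N_k$ lie in $S$ is
$$
\ll (s+1)\frac{(\log K)^2}{\log\log K}\,.
$$
\end{theorem}

For instance, if $0<\theta<1$, then $P(N_k)>k^\theta$ for all but $O_\theta(K^\theta\log K)$ even $k\leq K$ (see Corollary~\ref{corollary: theta}).

In \S\ref{section: counting} we turn to the number $I(x)$ of irregular primes up to $x$. Siegel \cite{Sie64} conjectured that these primes have density $1-e^{-1/2}$. Luca, Pizarro-Madariaga, and Pomerance \cite{LPP15} proved that
$$
I(x)\geq (1+o(1))\frac{\log\log x}{\log\log\log x}\,,
$$
and obtained $I(x)\gg \log x/(\log\log x)^2$ under an unproved hypothesis from Diophantine approximation. The number of indices $k$ with $N_k\leq x$ has order $\log x/\log\log x$, so this is the lower bound one would get from knowing that each numerator contributes a new prime. We reach it for a rather dense set of values of $x$.

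\begin{theorem}\label{theorem: irregular}
There is a constant $c>0$ with the following property. For every sufficiently large $X$, the interval $[X^{1/\log\log X},X]$ contains a number $x$ such that
$$
I(x)\geq c\,\frac{\log x}{\log\log x}\,.
$$
\end{theorem}

As in \cite{BL12} and \cite{LPP15}, we use Euler's formula to pass from products of the $N_k$ to linear forms in the numbers $\log\zeta(k)$. The idea of playing a supply of multiplicative relations against an analytic expansion also occurs in the work of Schinzel and Wirsing \cite{SW87} on the partition function. We need no lower bounds from transcendence theory, and instead count the values of the linear forms. If the numerators involve few primes, there are few values (Lemma \ref{lemma: upper}). On the other hand, generalized Vandermonde determinants produce linear forms from which the Euler product below a given prime $q$ has been removed. These forms decay like $q^{-k}$ rather than $2^{-k}$, and give $q^{M/4}$ distinct values from \emph{any} set of $M$ indices (Proposition \ref{proposition: lower}). We can let $q$ be a power of $\log K$, and the resulting factor $\log\log K$ is what takes us past the primes up to $K$. This construction is carried out in \S\ref{section: forms}, after the preliminary \S\ref{section: preliminaries}, and is illustrated in \S\ref{section: examples}.

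\vskip 0.3truecm
\textbf{Notation and conventions.} The letters $p$ and $q$ denote primes, and $k$, with or without decorations, denotes a positive even integer. We write $\Ee(K)$ for the set of even integers in $[2,K]$. A property holds for \emph{almost all} even $k$ if it fails for $o(K)$ elements of $\Ee(K)$. Implied constants are absolute unless a subscript indicates otherwise. We write $\pi(y)$ for the number of primes up to $y$, and $v_p$ for the $p$-adic valuation. The height of a positive rational number $\rho=a/b$ in lowest terms is
$$
h(\rho):=\log(ab)=\sum_p|v_p(\rho)|\log p\,.
$$
It satisfies $h(\rho^{-1})=h(\rho)$ and $h(\rho\rho')\leq h(\rho)+h(\rho')$. Moreover,
\begin{equation}\label{equation: Liouville}
|\log\rho|\geq \frac{1}{\max(a,b)}\geq e^{-h(\rho)}\qquad\text{if }\rho\neq1\,.
\end{equation}

\section{Preliminaries}\label{section: preliminaries}

We first collect some classical facts on $N_k$ and $D_k$. We then bound the number of distinct products of zeta values in terms of the primes that occur in them.

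\subsection{Numerators and denominators}

Euler's formula reads
\begin{equation}\label{equation: Euler}
\zeta(k)=\frac{(2\pi)^k\,N_k}{2\,D_k\,(k-1)!}\,.
\end{equation}

\begin{lemma}\label{lemma: classical}
The following statements hold.
\begin{enumerate}[i)]
\item $D_k$ divides $k\prod_{p-1\mid k}p$. In particular, $P(D_k)\leq k+1$ and $D_k\leq k\,4^{k+1}$.
\item $\sum_{k\in\Ee(K)}\log D_k\ll K\log K$ for $K\geq 2$.
\item $N_k\leq k^k$.
\item Every prime factor of $N_k$ is an irregular prime.
\end{enumerate}
\end{lemma}

\begin{proof}
By the theorem of von Staudt and Clausen \cite[Thm. 5.10]{Was97}, the denominator of $B_k$ is $\prod_{p-1\mid k}p$. Together with the bound $\prod_{p\leq n}p\leq 4^n$, this gives $i)$. The sum in $ii)$ is then at most
$$
K\log K+\sum_{p\leq K+1}\frac{K}{p-1}\log p\ll K\log K\,.
$$
From (\ref{equation: Euler}), $i)$, and $\zeta(k)<2$, we get $N_k\leq 16\,k!\,(2/\pi)^k$. This is at most $k^k$ for $k\geq4$, and $N_2=1$, which proves $iii)$. Finally, suppose that $p\mid N_k$. Then $p-1\nmid k$, since otherwise $v_p(B_k)=-1$. Hence $k\equiv j\pmod{p-1}$ for an even $j$ with $2\leq j\leq p-3$. Kummer's congruence $B_k/k\equiv B_j/j\pmod p$ (see \cite[Cor. 5.14]{Was97}) shows that $(p,j)$ is an irregular pair.
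\end{proof}

\subsection{Products of even zeta values}

Set $\ell_k:=\log\zeta(k)$. The Euler product gives
\begin{equation}\label{equation: series}
\ell_k=\sum_{n\geq2}\frac{c_n}{n^k}\,,\qquad\text{where}\quad
c_n:=\begin{cases}1/m&\text{if $n=p^m$ for a prime $p$,}\\ 0&\text{if $n$ is not a prime power.}\end{cases}
\end{equation}
Comparison with an integral shows that, for every integer $a\geq2$,
\begin{equation}\label{equation: tail}
\sum_{n\geq a}n^{-k}\leq a^{-k}\left(1+\frac{a}{k-1}\right)\leq (a+1)\,a^{-k}\,.
\end{equation}
Since $0\leq c_n\leq 1$, we deduce that
\begin{equation}\label{equation: decay}
0<\ell_{k+2}\leq\frac{\ell_k}{4}\qquad\text{and}\qquad \ell_k\leq 3\cdot2^{-k}\,.
\end{equation}

\begin{definition}
Let $u_k:=\zeta(k)/\pi^k\in\Q$. For $A\subseteq\Ee(K)$, a real number $H\geq1$, and a prime $p$, set
$$
\Vv(A,H):=\Big\{\sum_{k\in A}e_k\ell_k\,:\,e_k\in\Z,\ |e_k|\leq H\Big\}\,,\qquad V_p(A):=\sum_{k\in A}|v_p(u_k)|\,.
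$$
\end{definition}

\begin{lemma}\label{lemma: upper}
For $K\geq2$, $A\subseteq\Ee(K)$, and $H\geq1$, we have
\begin{equation}\label{equation: upper}
|\Vv(A,H)|\leq(1+2HK^2)\prod_p\big(1+2HV_p(A)\big)\,.
\end{equation}
Moreover, $V_p(A)\ll K^2\log K$ for every $p$, and $V_p(A)=\sum_{k\in A}v_p(N_k)$ for $p>K+1$.
\end{lemma}

\begin{proof}
We can write
$$
\sum_{k\in A}e_k\ell_k=\Big(\sum_{k\in A}ke_k\Big)\log\pi+\sum_p\Big(\sum_{k\in A}e_kv_p(u_k)\Big)\log p\,.
$$
If $|e_k|\leq H$, the coefficient of $\log \pi$ is an integer of absolute value at most $HK^2$, and that of $\log p$ is an integer of absolute value at most $HV_p(A)$. This proves (\ref{equation: upper}). By (\ref{equation: Euler}), we have
$$
u_k=\frac{2^{k-1}N_k}{D_k\,(k-1)!}\,.
$$
Lemma \ref{lemma: classical} now gives $h(u_k)\ll k\log k$, and $v_p(u_k)=v_p(N_k)$ for $p>k+1$. The last two assertions follow by summing over $A$.
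\end{proof}

\section{Linear forms in logarithms of zeta values}\label{section: forms}

In this section we bound $|\Vv(A,H)|$ from below. In \S\ref{section: almost all}, $A$ will be a set of exceptional indices, about which we know only its size. The construction must therefore work without any assumption on the gaps of $A$.

\subsection{Removing the first terms of the Euler product}

\begin{lemma}\label{lemma: block}
Let $q$ be an odd prime, and let $r$ be the number of prime powers $n$ with $2\leq n<q$. Let $k_0<\dots<k_r$ be positive even integers with $k_r-k_0\leq W$. Then there are integers $a_0,\dots,a_r$ with $|a_j|\leq q^{qW}$ such that
$$
q^{-W-k_0}\leq\sum_{j=0}^ra_j\ell_{k_j}\leq q^{qW-k_0}\,.
$$
\end{lemma}

\begin{proof}
Let $n_1<\dots<n_r$ be the prime powers below $q$. We have $1\leq r\leq q-2$ and $W\geq2r$, and hence
\begin{equation}\label{equation: exponent}
r(W+1)+2\leq (q-2)W+r+2\leq qW\,.
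\end{equation}
Put $d_j:=k_r-k_j$, so that $0\leq d_j\leq W$, and define integers $a_j$ by
$$
\phi(t):=\det\begin{pmatrix}
n_1^{d_0}&\dots&n_1^{d_r}\\
\vdots&&\vdots\\
n_r^{d_0}&\dots&n_r^{d_r}\\
t^{d_0}&\dots&t^{d_r}
\end{pmatrix}=\sum_{j=0}^ra_jt^{d_j}\,.
$$
Up to sign, each $a_j$ is an $r\times r$ determinant with entries in $[1,q^W]$. Thus
\begin{equation}\label{equation: coefficients}
\sum_{j=0}^r|a_j|\leq(r+1)!\,q^{rW}\leq q^{r(W+1)}\,,
\end{equation}
and (\ref{equation: exponent}) gives $|a_j|\leq q^{qW}$.

The polynomial $\phi$ vanishes at $n_1,\dots,n_r$, and we claim that it has no other positive root. If $t_0$ were one, the columns of the matrix would be linearly dependent at $t=t_0$. There would then be a nonzero real polynomial with at most $r+1$ terms and with the $r+1$ positive roots $n_1,\dots,n_r,t_0$. This contradicts Descartes' rule of signs. Hence $\phi$ has constant sign on $[q,\infty)$, and after changing the signs of all the $a_j$ we may assume that it is positive there.

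By (\ref{equation: series}), we have
$$
\lambda:=\sum_{j=0}^ra_j\ell_{k_j}=\sum_{n\geq2}c_n\,\frac{\phi(n)}{n^{k_r}}=\sum_{n\geq q}c_n\,\frac{\phi(n)}{n^{k_r}}\,.
$$
All terms of the last sum are nonnegative. Since $c_q=1$ and $\phi(q)$ is a positive integer, we get $\lambda\geq q^{-k_r}\geq q^{-W-k_0}$. In the other direction, (\ref{equation: coefficients}), (\ref{equation: tail}), and (\ref{equation: exponent}) give
$$
\lambda\leq\Big(\sum_{j=0}^r|a_j|\Big)\sum_{n\geq q}n^{-k_0}\leq q^{r(W+1)+2-k_0}\leq q^{qW-k_0}\,.
$$
\end{proof}

\subsection{A lower bound for the number of values}

\begin{proposition}\label{proposition: lower}
Let $q$ be an odd prime, and let $A\subseteq\Ee(K)$ be a set with $M\geq4q$ elements. If $H\geq q^{15q^2K/M}$, then
$$
|\Vv(A,H)|\geq q^{M/4}\,.
$$
\end{proposition}

\begin{proof}
Let $r$ be as in Lemma \ref{lemma: block}, and set
$$
g:=r+1\,,\qquad W:=\left\lceil\frac{4qK}{M}\right\rceil\,,\qquad T:=2(q+1)W\,,\qquad b:=q^{T/2}\,.
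$$
We have $g<q$ and $W\leq5qK/M$. Therefore $2g\leq T\leq15q^2K/M$, and in particular $q^T\leq H$.

List $A$ in increasing order and cut it into $\lfloor M/g\rfloor$ blocks of $g$ successive elements, ignoring any that are left over. Call a block \emph{short} if its largest and smallest elements differ by at most $W$. These differences add up to at most $K$, so the number of blocks that are not short is at most $K/W\leq M/(4g)$. Since $M\geq4g$, the number of short blocks is at least
$$
\frac Mg-1-\frac{M}{4g}\geq\frac{M}{2g}\,.
$$

We now thin out the short blocks. Select the first one, discard those whose smallest element exceeds that of the selected block by less than $T$, and repeat with the remaining ones. The smallest elements of distinct blocks differ by at least $2g$, so each step uses up at most $\lceil T/(2g)\rceil\leq T/g$ blocks. We obtain $J\geq M/(2T)$ disjoint short blocks, whose smallest elements $m_1<\dots<m_J$ satisfy $m_{i+1}\geq m_i+T$.

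Let $\lambda_i>0$ be the linear form that Lemma \ref{lemma: block} attaches to the $i$th selected block. Then
$$
\frac{\lambda_{i+1}}{\lambda_i}\leq\frac{q^{qW-m_i-T}}{q^{-W-m_i}}=q^{(q+1)W-T}=\frac1b\,.
$$
It follows that $(b-1)\sum_{j>i}\lambda_j<\lambda_i$ for every $i$. Hence the $b^J$ numbers
$$
\sum_{i=1}^Jx_i\lambda_i\,,\qquad x_i\in\{0,1,\dots,b-1\}\,,
$$
are distinct. As the blocks are disjoint, each of these numbers is an integral combination of the $\ell_k$, for $k\in A$, with coefficients of absolute value at most $b\,q^{qW}\leq q^T\leq H$. We conclude that $|\Vv(A,H)|\geq b^J=q^{TJ/2}\geq q^{M/4}$.
\end{proof}

\section{The largest prime factor for almost all indices}\label{section: almost all}

We now compare Lemma \ref{lemma: upper} with Proposition \ref{proposition: lower}, letting $q$ grow slowly with $K$.

\begin{proof}[Proof of Theorem \ref{theorem: main}]
Let $A:=\{k\in\Ee(K)\,:\,P(N_k)\leq y\}$ and $M:=|A|$. Since $M\leq K\leq y$, we may assume that $K$ exceeds any fixed absolute constant. We may also assume that
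$$
M\geq\frac{K}{(\log K)^{1/4}}\,,
$$
because otherwise the required bound already holds. Choose a prime $q$ with
$$
(\log K)^{1/5}\leq q\leq2(\log K)^{1/5}\,.
$$
Then $q$ is odd, $M\geq4q$, and
$$
15q^2\,\frac KM\,\log q\ll(\log K)^{13/20}\log\log K=o(\log K)\,.
$$
Proposition \ref{proposition: lower} thus applies with $H=K$.

For this value of $H$ and large $K$, each factor on the right of (\ref{equation: upper}) is at most $K^4$. If $p>y$, then $p>K+1$ and $p$ divides no $N_k$ with $k\in A$. In this case $V_p(A)=0$, and the factor at $p$ is $1$. We obtain
$$
q^{M/4}\leq|\Vv(A,K)|\leq K^{4(\pi(y)+1)}\,.
$$
Taking logarithms and using Chebyshev's bound $\pi(y)\ll y/\log y\leq y/\log K$, we find
$$
M\leq\frac{80\,(\pi(y)+1)\log K}{\log\log K}\ll\frac{y}{\log\log K}\,.
$$

For the second assertion, fix $\delta>0$ and take $y=\delta K\log\log K$, which is at least $K+1$ for large $K$. There is a number $k_\delta$, independent of $K$, such that $\varepsilon(k)\,k\log\log k\leq y$ whenever $k_\delta\leq k\leq K$. Hence at most $k_\delta+O(\delta K)$ elements of $\Ee(K)$ violate the stated inequality. Since $\delta$ is arbitrary, they form a set of density zero.
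\end{proof}

\begin{remark}
The removal of Euler factors is essential here. The decay (\ref{equation: decay}) alone gives $4^M$ distinct values, and any fixed $q$ gives $e^{O(M)}$. Our upper bound for the contribution of the primes $p\leq K+1$ to (\ref{equation: upper}) is already exponential in $K$. To conclude that $M=o(K)$, we therefore need $q\rightarrow\infty$.
\end{remark}

\section{Numerators supported on a prescribed set of primes}\label{section: prescribed}

Lemma \ref{lemma: upper} pays for every prime dividing $D_k\,(k-1)!$, which is too costly when $S$ is small. In this section we leave these primes out of the count. We use only products in which the factorials nearly cancel, and control what remains of them by (\ref{equation: Liouville}).

\begin{proof}[Proof of Theorem \ref{theorem: S}]
Let $A$ be the set of indices to be counted, and put $M:=|A|$ and $m:=\lfloor M/4\rfloor$. We may assume that $K$ is large and that $m\geq1$. Group the smallest $4m$ elements of $A$ into $2m$ pairs $k<k'$ of successive elements. For each pair, (\ref{equation: Euler}) gives
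\begin{equation}\label{equation: ratio}
\frac{\zeta(k)}{\zeta(k')}=(2\pi)^{k-k'}\,\frac{N_k}{N_{k'}}\,\rho\,,\qquad\text{where}\quad\rho:=\frac{D_{k'}\,(k'-1)!}{D_k\,(k-1)!}\,.
\end{equation}
We have $h(\rho)\leq(k'-k)\log K+\log D_k+\log D_{k'}$. By part $ii)$ of Lemma \ref{lemma: classical}, the sum of these heights over all pairs is at most $CK\log K$, for an absolute constant $C\geq1$. Keep the $m$ pairs with the smallest heights, and label them $k_1<k_1'<\dots<k_m<k_m'$. The corresponding numbers $\rho_i$ satisfy
\begin{equation}\label{equation: heights}
h(\rho_i)\leq\frac{CK\log K}{m}\,.
\end{equation}

Set $\mu_i:=\ell_{k_i}-\ell_{k_i'}$. By (\ref{equation: decay}), we have $\frac34\ell_{k_i}\leq\mu_i\leq\ell_{k_i}$. Since $k_{i+1}\geq k_i+4$, this gives $0<\mu_{i+1}\leq\mu_i/12$. Therefore, any two distinct subsets $U,U'\subseteq\{1,\dots,m\}$ satisfy
\begin{equation}\label{equation: small}
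0<\Big|\sum_{i\in U}\mu_i-\sum_{i\in U'}\mu_i\Big|\leq2\mu_1\leq6\cdot2^{-K/2}\,.
\end{equation}

Let $t:=\lfloor m/(10C\log K)\rfloor$, so that $M\ll(t+1)\log K$. If $t=0$, we are done. Otherwise, to each $U\subseteq\{1,\dots,m\}$ with $t$ elements we attach
$$
\Theta(U):=\Big(\sum_{i\in U}(k_i'-k_i),\ \prod_{i\in U}\frac{N_{k_i}}{N_{k_i'}}\Big)\,.
$$
We claim that $\Theta$ is injective. Suppose that $\Theta(U)=\Theta(U')$ with $U\neq U'$. By (\ref{equation: ratio}), we have
$$
\sum_{i\in U}\mu_i-\sum_{i\in U'}\mu_i=\log\sigma\,,\qquad\text{where}\quad\sigma:=\prod_{i\in U}\rho_i\prod_{i\in U'}\rho_i^{-1}\in\Q\,.
$$
The left inequality of (\ref{equation: small}) shows that $\sigma\neq1$, and (\ref{equation: heights}) gives $h(\sigma)\leq2tCK(\log K)/m\leq K/5$. From (\ref{equation: Liouville}) and (\ref{equation: small}) we get $e^{-K/5}\leq6\cdot2^{-K/2}$. This is false for large $K$, because $\frac12\log2>\frac15$, and the claim follows.

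The first coordinate of $\Theta(U)$ is an integer in $[0,K]$. The second is a positive rational number determined by its valuations at the $s$ primes of $S$. By part $iii)$ of Lemma \ref{lemma: classical}, each of these valuations is $O(K^2\log K)$. For large $K$, the map $\Theta$ thus takes at most $K^{3(s+1)}$ values, and so
$$
(\log K)^t\leq\left(\frac mt\right)^t\leq\binom mt\leq K^{3(s+1)}\,.
$$
Hence $t\leq3(s+1)\log K/\log\log K$, and the theorem follows from $M\ll(t+1)\log K$.
\end{proof}

\begin{corollary}\label{corollary: theta}
Let $0<\theta<1$. The number of $k\in\Ee(K)$ with $P(N_k)\leq k^\theta$ is $O_\theta(K^\theta\log K)$.
\end{corollary}

\begin{proof}
For $L\geq16$, apply Theorem \ref{theorem: S} to the interval $(L/2,L]$ and to the set $S$ of primes up to $L^\theta$. Since $\pi(L^\theta)+1\ll_\theta L^\theta/\log L$, this interval contains $O_\theta(L^\theta\log L)$ of the indices in question. It remains to sum over $L=K,K/2,K/4,\dots$
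\end{proof}

\section{The counting function of irregular primes}\label{section: counting}

In \S\ref{section: almost all}, we bounded every factor of (\ref{equation: upper}) by a power of $K$. This is wasteful for a very large prime, which cannot divide the numerators to a high total multiplicity. If irregular primes were scarce over a long range, most of them would be very large. Keeping track of their sizes then saves a factor $\log K$.

\begin{proof}[Proof of Theorem \ref{theorem: irregular}]
Fix a prime $q>e^{40}$, and set $H:=q^{30q^2}$. Choose $c>0$ so small that
\begin{equation}\label{equation: choice}
2c\log(2H)+2c\log\left(1+\frac1{2c}\right)+5c<1\,.
\end{equation}
Let $X$ be large, and write $Y:=\log X$ and $x_0:=X^{1/\log Y}$. Suppose, for a contradiction, that
\begin{equation}\label{equation: hypothesis}
I(x)<c\,\frac{\log x}{\log\log x}\qquad\text{for all }x\in[x_0,X]\,.
\end{equation}
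Let $K$ be the largest even integer with $K\log K\leq Y$. Then $K\sim Y/\log Y$, and $N_k\leq X$ for all $k\in\Ee(K)$ by Lemma \ref{lemma: classical}. Take $A=\Ee(K)$ and write $V_p$ for $V_p(A)$.

Proposition \ref{proposition: lower}, with $M=K/2$, gives $|\Vv(A,H)|\geq q^{K/8}\geq e^{5K}$. As $H$ is fixed, each factor on the right of (\ref{equation: upper}) is at most $K^3$ for large $K$. By the prime number theorem, the first factor and those with $p\leq K+1$ have product at most $K^{3(\pi(K+1)+1)}\leq e^{4K}$. Let $S$ be the set of primes $p>K+1$ dividing some $N_k$ with $k\in A$. We have shown that
\begin{equation}\label{equation: large primes}
\sum_{p\in S}\log(1+2HV_p)\geq K\,.
\end{equation}
In particular, $S$ is not empty. Its elements are irregular primes not exceeding $X$. By (\ref{equation: hypothesis}), its cardinality $s$ satisfies $s\leq cY/\log Y\leq2cK$.

For $p\in S$, put $w_p:=V_p(\log p)/Y$. Then
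$$
\sum_{p\in S}w_p\leq\frac1Y\sum_{k\in A}\log N_k\leq K\,.
$$
Since $\log p\leq Y$, we also have
\begin{equation}\label{equation: split}
\log(1+2HV_p)\leq\log(2H)+\log(1+w_p)+\log\frac{Y}{\log p}\,.
\end{equation}
We sum the three terms on the right over $S$. The first contributes at most $2cK\log(2H)$. For the second, we use the concavity of the logarithm and the fact that $s\log(1+K/s)$ increases with $s$. This yields
$$
\sum_{p\in S}\log(1+w_p)\leq s\log\left(1+\frac Ks\right)\leq2cK\log\left(1+\frac1{2c}\right)\,.
$$
For the third, we have
$$
\sum_{p\in S}\log\frac{Y}{\log p}=\sum_{p\in S}\int_p^X\frac{dx}{x\log x}\leq\int_2^X\frac{I(x)}{x\log x}\,dx\,.
$$
On $[x_0,X]$ we have $\log\log x\geq\frac12\log Y$, and so $I(x)\leq2c\log x/\log Y$ by (\ref{equation: hypothesis}). This range contributes at most $2cY/\log Y$ to the integral. The range $[2,x_0]$ contributes at most
$$
I(x_0)\,(\log\log x_0-\log\log2)\leq\frac{2cY}{(\log Y)^2}\,\log Y=\frac{2cY}{\log Y}\,.
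$$
The integral is therefore at most $4cY/\log Y\leq5cK$. By (\ref{equation: choice}) and (\ref{equation: split}), the left side of (\ref{equation: large primes}) is less than $K$, which is the desired contradiction.
\end{proof}

\section{Examples and numerical data}\label{section: examples}

\subsection{Examples}

We write down the forms of Lemma \ref{lemma: block} in the two simplest cases.

\begin{example}
Let $q=3$, so that $r=1$. For the block $\{k,k+w\}$ we have $\phi(t)=\pm(t^w-2^w)$, and the resulting form is
$$
\ell_k-2^w\ell_{k+w}=\sum_{n\geq3}\frac{c_n}{n^k}\left(1-\frac{2^w}{n^w}\right)\,.
$$
Its coefficients grow exponentially with the gap $w$. This is why only short blocks are used in Proposition~\ref{proposition: lower}.
\end{example}

\begin{example}
Let $q=5$, so that the terms $n=2,3,4$ are removed. For the block $\{k,k+2,k+4,k+6\}$, the polynomial $\phi$ is a constant multiple of $(t^2-4)(t^2-9)(t^2-16)$. Dividing by this constant, we obtain
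$$
\log\frac{\zeta(k)\,\zeta(k+4)^{244}}{\zeta(k+2)^{29}\,\zeta(k+6)^{576}}=\frac{3024}{15625}\cdot5^{-k}+O(7^{-k})\,.
$$
\end{example}

\subsection{Numerical data}

Table \ref{table: numerators} recalls the classical factorizations of the first numerators different from $1$. In this range every prime factor of $N_k$ exceeds $k+1$. Small prime factors appear later through Kummer's congruence. For example, the irregular pair $(37,32)$ forces $37\mid N_k$ for all $k\equiv32\pmod{36}$. Corollary \ref{corollary: index} says that primes inherited in this way from smaller indices almost never account for the whole of $N_k$.

\begin{table}[h]
\begin{center}
\caption{The first nontrivial numerators $N_k$.}\label{table: numerators}
\vspace{5pt}
\begin{tabular}{|r|l||r|l|}\hline
$k$ & $N_k$ & $k$ & $N_k$\\\hline
$12$ & $691$ & $24$ & $103\cdot2294797$\\
$16$ & $3617$ & $26$ & $657931$\\
$18$ & $43867$ & $28$ & $9349\cdot362903$\\
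$20$ & $283\cdot617$ & $30$ & $1721\cdot1001259881$\\
$22$ & $131\cdot593$ & $32$ & $37\cdot683\cdot305065927$\\\hline
\end{tabular}
\end{center}
\end{table}

\end{document}
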